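# The $\mathbb E_3$ derived Satake equivalence over the sphere spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a complex reductive group. We give a Langlands dual description of the spherical Hecke category of $G$, with its $\mathbb E_3$ fusion-convolution product, for coefficients in the sphere spectrum and, more generally, in any presentably symmetric monoidal stable $\infty$-category. Whittaker sheaves of spectra form an $\mathbb E_2$-monoidal lift of the category of representations of the dual group. We prove that spherical sheaves with bounded support are exactly the objects with bounded weights in the $\mathbb E_2$-center of this lift. No prime is inverted, and the derived Satake theorem in characteristic zero is not used.

## 1. Introduction

### 1.1. Main results

Let $G$ be a connected complex reductive group and $\check G$ its split dual group over $\mathbb Z$. Put $\mathcal O=\mathbb C[[z]]$, $\mathcal K=\mathbb C((z))$ and $\mathrm{Gr}=G_{\mathcal K}/G_{\mathcal O}$. The $G_{\mathcal O}$-orbits $\mathrm{Gr}^\lambda$ are indexed by dominant coweights. Let $\mathcal E$ be a presentably symmetric monoidal stable $\infty$-category. When $\mathcal E$ is the category of modules over an $\mathbb E_\infty$-ring $R$, we write $R$ in place of $\mathcal E$. The sphere spectrum is $\mathbb S$.

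**Notation 1.1.** A *bound* is a finite set $\Omega$ of dominant coweights which is closed downwards for the dominance order.

- $\mathrm{Sph}(G;\mathcal E)_\Omega$ is the $\infty$-category of $G_{\mathcal O}$-equivariant constructible $\mathcal E$-valued sheaves on $\bigcup_{\lambda\in\Omega}\mathrm{Gr}^\lambda$, in the analytic topology. The colimit of these categories in $\mathrm{Pr}^{\mathrm L}$ is $\mathrm{Sph}(G;\mathcal E)$. The objects with bounded support and compact stalks form $\mathrm{Sph}(G;\mathcal E)^{\mathrm{loc.c}}$.
- $\mathrm{Rep}(\check G;\mathbb Z)$ is the Ind-completion of the bounded derived category of finitely generated representations. It carries the symmetry produced by fusion: the flip is multiplied by $-1$ on a pair of odd representations, the parity of $\lambda$ being that of $\dim\mathrm{Gr}^\lambda$.
- For an $\mathcal E$-linear $\mathbb E_2$-monoidal category $\mathcal W$, the center $\mathrm Z_{\mathbb E_2}(\mathcal W)$ is the universal $\mathcal E$-linear $\mathbb E_3$-monoidal category acting on it [HA, §5.3.1]. We write $\Phi$ for its forgetful functor to $\mathcal W$.

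In Sections 2 and 3 we construct, from Whittaker sheaves, an $\mathbb E_2$-monoidal category $\mathrm{Rep}(\check G;\mathbb S)$ with compact dualizable generators $\Delta_\lambda$. There is an $\mathbb E_2$-monoidal equivalence
$$\mathrm{Rep}(\check G;\mathbb S)\otimes\mathbb Z\simeq\mathrm{Rep}(\check G;\mathbb Z)$$
which takes $\Delta_\lambda$ to the Weyl module of highest weight $\lambda$. Put $\mathrm{Rep}(\check G;\mathcal E)=\mathrm{Rep}(\check G;\mathbb S)\otimes\mathcal E$. A central object has *weights in $\Omega$* if its image under $\Phi$ lies in the $\mathcal E$-linear localizing subcategory generated by the $\Delta_\lambda$ with $\lambda\in\Omega$.

**Theorem 1.2 (Main result).** *For every $G$ and $\mathcal E$ there is an $\mathcal E$-linear, colimit-preserving, $\mathbb E_3$-monoidal functor*
$$\mathrm{Sat}:\mathrm{Sph}(G;\mathcal E)\longrightarrow \mathrm Z_{\mathbb E_2}\big(\mathrm{Rep}(\check G;\mathcal E)\big)$$
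*with the following properties.*

1. *For every bound $\Omega$, it is an equivalence from $\mathrm{Sph}(G;\mathcal E)_\Omega$ onto the full subcategory of central objects with weights in $\Omega$.*
2. *A sheaf $F$ with bounded support has compact stalks if and only if $\Phi\,\mathrm{Sat}(F)$ is compact.*

A compact object has bounded weights, so we obtain the following.

**Corollary 1.3.** *For every $\mathbb E_\infty$-ring $R$ there is an $\mathbb E_3$-monoidal equivalence*
$$\mathrm{Sph}(G;R)^{\mathrm{loc.c}}\simeq\{Z\in \mathrm Z_{\mathbb E_2}(\mathrm{Rep}(\check G;R)) : \Phi(Z)\text{ is compact}\}.$$
*Its Ind-completion describes the renormalized spherical Hecke category.*

The case $\Omega=\{0\}$ recovers the stable homotopy theory of $BG$ from the dual group.

**Corollary 1.4.** *The central objects with weights in $\{0\}$ form the category $\mathrm{Fun}(BG,\mathcal E)$. In particular, the $\mathbb E_2$-Hochschild cohomology of $\mathrm{Rep}(\check G;R)$, that is, the endomorphism ring of the unit of its center, is $C^*(BG;R)$.*

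For $R=\mathbb S$ this is the stable cohomotopy of $BG$. For $R=KU$, its $\pi_0$ is the completed representation ring of $G$.

### 1.2. Motivation: the derived Satake theorem

Mirković and Vilonen [MV07] describe the perverse objects of the spherical Hecke category. Bezrukavnikov and Finkelberg [BF08] describe the whole monoidal triangulated category for coefficients of characteristic zero. Following a conjecture of Drinfeld, Gaitsgory and Lurie proposed that this description should come from a functor to an $\mathbb E_2$-center, produced by the action on Whittaker sheaves. Campbell and Raskin [CR23] explain this proposal and carry it out for D-modules, with factorization categories in place of $\mathbb E_2$-categories. Our functor follows the same proposal.

Nocera [Noc20] puts an $\mathbb E_3$-structure on the spherical Hecke category for arbitrary $\mathcal E$, and expects the characteristic zero equivalence to be $\mathbb E_3$-monoidal. His generality raises a further question: what is the dual side for general $\mathcal E$? Riche [Ric17] treats a mixed modular version, under restrictions on the characteristic. Devalapurkar [Dev23] studies complex oriented coefficients over the regular locus. The idea that Whittaker sheaves of spectra should give a dual group over $\mathbb S$ is due to Lurie [Lur10]. Theorem 1.2 answers the question for all coefficients at once.

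**Remark 1.5.** If $R$ is $\mathbb Z$ or a field, Proposition 3.5 identifies the right side of Corollary 1.3 with equivariant coherent complexes on the derived self-intersection $1\times_{\check G}1$. Over $\mathbb S$ the dual side has no such formula, since $\mathrm{Rep}(\check G;\mathbb S)$ comes only with an $\mathbb E_2$-structure. A finiteness condition in the theorem is necessary: already in characteristic zero, $\mathrm{Sat}$ kills the anti-tempered objects [AG15, §12].

**Remark 1.6.** We need the fusion-convolution product together with its Whittaker module, so we construct both in Section 2. The theorem refers to this model of the $\mathbb E_3$-structure. We neither use the model of [Noc20] nor compare the two.

### 1.3. Outline of the work

In Section 2 we show that fusion is a unique extension of sheaves over a simplex of colliding points. This gives the $\mathbb E_3$-structure and its action on Whittaker sheaves. In Section 3 we lift Weyl modules and tilting modules to $\mathbb S$, and use them to put a t-structure on the center.

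Section 4 proves the theorem. Over $\mathbb Z$, each side is controlled by a comonad on $\mathrm{Rep}(\check G;\mathbb Z)$. On the dual side its cohomology is $\bigwedge^*\check{\mathfrak g}$. On the automorphic side it is given by a bialgebra, which Artin vanishing confines to degrees at most $\dim G$. A linking number computation produces $\dim G$ classes in degree one, and Hopf's argument leaves room for nothing else. The t-structures then carry the equivalence to $\mathbb S$, and base change carries it to $\mathcal E$. Two auxiliary results are proved in the appendix.

**Conventions.** Until §4.4, $R$ is $\mathbb S$ or $\mathbb Z$, and we write $\mathrm{Sph}(R)$ for $\mathrm{Sph}(G;R)$. We write $\mathrm{Hom}$ for mapping spectra, $(-)^\vee$ for duals and $C_c$ for compactly supported cochains. T-structures are indexed cohomologically, so connective objects lie in degrees $\le0$. A *lattice* is a representation which is finitely generated and free over $\mathbb Z$.

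Fix a pinning of $G$, with torus $T$ and maximal unipotent subgroup $N$, and put $d=\dim G$. Let $e\in\mathrm{Gr}$ be the base point, $Y^\nu=N_{\mathcal K}z^\nu e$ and $Y=Y^0$. The character $\chi:N_{\mathcal K}\to\mathbb C$ is the sum of the residues of the simple root coordinates. It descends to a function on $Y$.

## 2. Fusion of spherical and Whittaker sheaves

### 2.1. Convolution in families

**Recall 2.1.** We use the following standard facts.

(a) One has $\mathrm{Sph}(G;\mathcal E)_\Omega=\mathrm{Sph}(\mathbb S)_\Omega\otimes\mathcal E$, by exodromy; see [Noc20, Appendix B]. The category $\mathrm{Sph}(R)_\Omega$ is glued from local systems on the classifying spaces of finitely many connected groups. The extensions by zero of the free local systems are compact generators with perfect stalks. The perverse t-structure is left and right complete.

(b) Every object $F$ of $\mathrm{Sph}(R)^{\mathrm{loc.c}}$ is dualizable for convolution. The argument of [FS21, §VI.8] needs only properness of the support and the isomorphism $\mathbb DF\boxtimes F'\simeq\mathcal Hom(p_1^*F,p_2^!F')$. By triangulation, the latter reduces to the constant sheaf on a simplex, so it holds for any $R$.

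(c) The perverse objects of $\mathrm{Sph}(\mathbb Z)^{\mathrm{loc.c}}$ are the finitely generated representations of $\check G$, compatibly with fusion [MV07]. Let $j_\lambda$ be the inclusion of $\mathrm{Gr}^\lambda$. Then $J_!(\lambda)={}^pH^0(j_{\lambda!}\mathbb Z[\dim\mathrm{Gr}^\lambda])$ is the Weyl module. The analogous object $J_*(\lambda)$ is the dual Weyl module.

**Construction 2.2.** A *family* $(S,x)$ consists of a locally closed convex subset $S$ of a Euclidean space and a nonempty finite set $x$ of affine maps $S\to\mathbb C$. Pulling back the Beilinson–Drinfeld spaces gives $G_{\mathcal O,x}$, $N_{\mathcal K,x}$, $\mathrm{Gr}_x$, $Y_x$ and $\mathrm{Hck}_x=G_{\mathcal O,x}\backslash\mathrm{Gr}_x$ over $S$. We define $\chi$ by summing residues over all the points.

View sheaves on $\mathrm{Hck}_x$ as invariant kernels $F(y,y')$ on $\mathrm{Gr}_x\times_S\mathrm{Gr}_x$. Those with bounded support form a monoidal category under convolution $\star$. It acts on sheaves on $\mathrm{Gr}_x\times\mathbb R$ by
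$$(F\star M)(y,t)=C_c\big(y',\,F(y,y')\otimes M(y',t)\big).$$
Here a sheaf on an ind-space is a system of sheaves compatible under ordinary restriction.

Let $N_{\mathcal K,x}$ act by $n(y,t)=(ny,t+\operatorname{Re}\chi(n))$. Let $\mathrm{Vac}_x$ be the extension by zero of the constant sheaf $R$ on the invariant subset
$$\{(y,t):y\in Y_x,\ t\ge\operatorname{Re}\chi(y)\}.$$
The extra real variable replaces the exponential sheaf, as in [Tam18].

For $a\in x$ and $F\in\mathrm{Sph}(R)^{\mathrm{loc.c}}$, let $F_a$ be the sheaf $F$ placed on the modifications at $a$, using the coordinate $z-a$. The functor $F\mapsto F_a$ is monoidal. Define:

- $\mathcal H(S,x)$, the thick subcategory generated by finite convolution products of sheaves $F_a$;
- $\mathcal W(S,x)$, the thick subcategory generated by the objects $F\star\mathrm{Vac}_x$ with $F\in\mathcal H(S,x)$.

By Recall 2.1(b), $\mathcal H(S,x)$ is rigid. For one point over a point, we get $\mathrm{Sph}(R)^{\mathrm{loc.c}}$ and a module category which we call $\mathcal W(R)^c$. Put $\mathcal W(R)=\mathrm{Ind}\,\mathcal W(R)^c$ and $\Psi(F)=F\star\mathrm{Vac}$.

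These categories are preserved by pullback in $S$. They are also preserved by external products of disjoint families, where we apply the $!$-pushforward along addition to the real variables. Both operations preserve $\mathrm{Vac}$.

To record this, let $\mathcal B$ be the ordinary category with objects $(S,(x^j)_{j\in J})$, where $J$ is finite and each $(S,x^j)$ is a family. A morphism to $(S',(y^l)_{l\in L})$ is an affine map $g:S'\to S$ together with a partially defined surjection $J\to L$. We require that $y^l=\bigcup_{j\mapsto l}g^*x^j$, and that the sets in this union be disjoint at every point of $S'$. Sheaves form a lax symmetric monoidal functor on correspondences [Vol21], [HM24]. So we obtain a functor
$$P:\mathcal B\to\mathrm{LMod}(\mathrm{Cat}_\infty),\qquad P(S,(x^j))=\prod_j\big(\mathcal H(S,x^j),\mathcal W(S,x^j)\big),$$
with values in pairs of a monoidal category and a module over it. All its operations are exact and $R$-linear in each variable, and are compatible with $\mathbb S\to\mathbb Z$.

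### 2.2. Specialization

**Lemma 2.3.** *Let $M=F\star\mathrm{Vac}_x$ with $F\in\mathcal H(S,x)$. Restriction to the unit section gives an isomorphism*
$$\mathrm{Hom}(M,\mathrm{Vac}_x)\simeq\mathrm{Hom}_{S\times\mathbb R}(e^*M,R_{S\times[0,\infty)}).$$

*Proof.* The sheaf $M$ is $N_{\mathcal K,x}$-equivariant. A closed half-line has no compactly supported cohomology, so $C_c(\{y\}\times\mathbb R,M)=0$ for every $y$. If $\chi$ is nontrivial on the stabilizer of $y$, then $M$ is also constant on $\{y\}\times\mathbb R$, and hence vanishes there. This applies whenever some component of $y$ lies in $Y^\nu$ with $\nu$ not dominant. Indeed, if $\alpha$ is simple and $\langle\alpha,\nu\rangle<0$, the root elements $u_\alpha(cz^{-1})$ fix $z^\nu e$.

Let $\overline Y_x\subset\mathrm{Gr}_x$ be the closed locus where the sections defined by highest weight vectors have no poles. It contains $Y_x$ as an open subset. Its other points have a component in some $Y^\nu$, where $\nu\ne0$ is a nonpositive rational combination of simple coroots. Such a $\nu$ is not dominant. Thus $M|_{\overline Y_x\times\mathbb R}$ is extended by zero from $Y_x\times\mathbb R$. Since $\mathrm{Vac}_x$ is supported on $\overline Y_x\times\mathbb R$, we may compute the mapping spectrum on $Y_x\times\mathbb R$.

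Root coordinates give a section of $N_{\mathcal K,x}\to Y_x$ and exhibit $Y_x$ as an increasing union of vector bundles over $S$. By equivariance, in the coordinate $t-\operatorname{Re}\chi$ both sheaves are pulled back from $S\times\mathbb R$. This pullback is fully faithful. ∎

For $F\in\mathrm{Sph}(R)^{\mathrm{loc.c}}$, define the *Whittaker coefficient*
$$\varphi(F)=C_c\big(\{y\in Y:\operatorname{Re}\chi(y)\le0\},F\big).$$
On sheaves with a given bound, a semialgebraic triangulation expresses $\varphi$ as a finite extension of shifted stalk functors. So $\varphi(F)$ is a perfect $R$-module, and $\varphi$ commutes with change of coefficients.

**Corollary 2.4.** *There is a natural isomorphism $\mathrm{Hom}(\Psi F,\Psi F')\simeq\varphi(F'^\vee\star F)^\vee$. In particular, mapping spectra in $\mathcal W(R)^c$ are perfect over $R$ and commute with $\mathbb S\to\mathbb Z$.*

*Proof.* By rigidity we may take $F'=\mathbf 1$. The sheaf $\chi_!(F|_Y)$ is locally constant on $\mathbb C^\times$, by equivariance under the cocharacter $2\rho^\vee$. The stalk of $e^*\Psi F$ at $t$ is its compactly supported cohomology on $\{\operatorname{Re}\le t\}$. This vanishes for $t<0$. For $t\geq0$ it maps isomorphically to $\varphi(F)$, because a half-open strip has no compactly supported cohomology. Hence $e^*\Psi F\simeq\varphi(F)\otimes R_{[0,\infty)}$, and Lemma 2.3 applies. ∎

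The next statement is a topological analogue of the unique extension of locally acyclic sheaves in [HS23].

**Proposition 2.5.** *Let $S$ be a simplex with barycentric coordinates $s_0,\dots,s_k$. Suppose that the functions in $x$ take distinct values at every point of $S^\circ=\{s_0>0\}$. Then restriction to the vertex $0$ is an equivalence on $\mathcal H(S,x)$ and on $\mathcal W(S,x)$.*

*Proof.* The generators lift, so it suffices to prove full faithfulness. By rigidity we need only consider maps from a generator to $\mathbf 1$, respectively to $\mathrm{Vac}_x$.

Let $j:S^\circ\to S$ be the inclusion. Every nonempty convex open subset of $S$ meets $S^\circ$ in a nonempty convex set, so $R_S\simeq j_*R_{S^\circ}$. The same then holds for $R_{S\times[0,\infty)}$. By smooth base change it holds for the constant sheaf on $BG_{\mathcal O,x}$, whose closed pushforward is $\mathbf 1$. Using Lemma 2.3 in the Whittaker case, we conclude that both mapping spectra are unchanged by restriction to $S^\circ$.

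Over $S^\circ$, factorization and the coordinates $z-a$ identify the spaces, the function $\chi$ and the generators with constant families. Since $S^\circ$ is convex, we may restrict further to the vertex. ∎

### 2.3. The $\mathbb E_3$-structure

**Construction 2.6.** Let $\mathcal D$ be the nonunital operad whose colours are the round open discs of radius $>1$ in $\mathbb C$. It has one operation $(U_i)\to V$ whenever the $U_i$ are disjoint and contained in $V$.

Let $\sigma=(U^0\to\dots\to U^k)$ be a chain in its category of operators $\mathcal D^\otimes$. Each $U^l$ is a tuple of discs with index set $I_l$, and the arrows cover partially defined surjections. For $i\in I_0$, let $c_l(i)$ be the centre of the disc of $U^l$ to which $i$ maps, when this is defined.

For $0\le a\le b\le k$, define $\sigma(a,b)\in\mathcal B$ as follows. Its base is the $a$-simplex and its index set is $I_b$. The family $x^j$ consists of the functions
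$$x_i=\sum_{l\le a}s_l\,c_l(i),\qquad i\in I_0\text{ mapping to }j .$$
By convexity they take values in $U^b_j$. Hence there are morphisms $\sigma(a,b)\to\sigma(a',b')$ for $a'\le a$ and $b\le b'$. Put
$$C(\sigma)=\lim_{a\le b}P(\sigma(a,b)).$$
A map $\theta:[k']\to[k]$ induces morphisms $\sigma(\theta a,\theta b)\to(\theta^*\sigma)(a,b)$ in $\mathcal B$, strictly compatible with composition. Thus $C$ is a functor on the opposite of the category of simplices of $\mathcal D^\otimes$.

**Theorem 2.7.** *Fusion and convolution make $\mathrm{Sph}(R)$ an $R$-linear $\mathbb E_3$-monoidal category, acting on the $R$-linear $\mathbb E_2$-monoidal category $\mathcal W(R)$. The unit of $\mathcal W(R)$ is $\mathrm{Vac}$, and $\Psi$ extends to a colimit-preserving $\mathbb E_2$-monoidal functor. These structures are compatible with $\mathbb S\to\mathbb Z$.*

*Proof.* Two functions $x_i,x_{i'}$ in the same family $x^j$ are distinct wherever $s_0>0$. Indeed, let $m$ be the last level at which $i$ and $i'$ have different images. Then $x_i-x_{i'}$ is a positive multiple of the difference of two points in disjoint discs of $U^m$.

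By Proposition 2.5, $P$ therefore inverts the arrows which decrease $a$. The zigzag $(0,0)\to(0,1)\leftarrow(1,1)\to\cdots$ is initial in the indexing poset, so $C(\sigma)\to C(U^0)$ is an equivalence. Hence $C$ inverts all maps of simplices which preserve the first vertex. The first-vertex functor is the localization at these maps [Cis19, Proposition 7.3.15], so $C$ descends to $\mathcal D^\otimes$. It sends tuples to products and inert maps to projections, so it is a $\mathcal D$-algebra. It is locally constant by translation invariance.

Locally constant $\mathcal D$-algebras are the same as nonunital $\mathbb E_2$-algebras [CC24, Theorem 2.3 and Remark 2.5]; compare [HA, Theorem 5.4.5.15]. Such an algebra is unital as soon as it has a quasi-unit [HA, Theorem 5.4.4.5]. Fusion with $(\mathbf 1,\mathrm{Vac})$ is computed along a segment by the sheaves $F_a$ and $F_a\star\mathrm{Vac}_x$. It is the identity on $\mathrm{Sph}(R)^{\mathrm{loc.c}}$ and sends $\Psi F$ to $\Psi F$. It is fully faithful on $\mathcal W(R)^c$ by Lemma 2.3, because $e^*(F_a\star\mathrm{Vac}_x)$ is constant along the whole segment. Thus fusion with $(\mathbf 1,\mathrm{Vac})$ is an idempotent equivalence, and so is homotopic to the identity.

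We obtain an $\mathbb E_2$-algebra in pairs, with exact and $R$-linear operations. By Ind-completion and additivity [HA, Theorem 5.1.2.2], $\mathrm{Ind}(\mathrm{Sph}(R)^{\mathrm{loc.c}})$ is an $\mathbb E_3$-algebra acting on $\mathcal W(R)$.

Finally, the functor $\mathrm{Ind}(\mathrm{Sph}(R)^{\mathrm{loc.c}})\to\mathrm{Sph}(R)$ is a localization, and its kernel is an ideal. Let $F$ lie in the kernel, and let $L$ be the free local system $R[G]$ on $BG$, placed at $e$. The compact objects of $\mathrm{Sph}(R)$ form an ideal of $\mathrm{Sph}(R)^{\mathrm{loc.c}}$ containing $L$. So $L\star F$ is a colimit of such objects and lies in the kernel, whence $L\star F=0$. But $\Psi L\simeq R[G]\otimes\mathrm{Vac}$ has the unit as a retract. Therefore $\Psi F=0$, and $F$ acts by zero on $\mathcal W(R)$. The whole structure descends to $\mathrm{Sph}(R)$ by [HA, Proposition 2.2.1.9]. ∎

We write $\otimes$ for fusion, and $\otimes_p$ for the product attached to a point $p\in\mathbb E_2(2)\simeq S^1$.

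## 3. The dual group over the sphere spectrum

**Definition 3.1.** Put $\mathrm{Rep}(\check G;\mathbb S)=\mathcal W(\mathbb S)$. The functor $\mathrm{Sat}$ is the one classifying the action of Theorem 2.7, tensored with $\mathcal E$. It satisfies $\Phi\circ\mathrm{Sat}=\Psi$.

### 3.1. Integral coefficients

The perverse sheaves corresponding to lattices are closed under convolution and form an ordinary category. The $\mathbb E_3$-structure on this category is therefore a symmetric monoidal structure. Its symmetry extends the factorization isomorphism $F_a\star F'_b\simeq F'_b\star F_a$ across $a=b$, so it is the fusion symmetry of [MV07, §5]. Passing to complexes gives an $\mathbb E_3$-monoidal functor $s:\mathrm{Rep}(\check G;\mathbb Z)\to\mathrm{Sph}(\mathbb Z)$.

**Proposition 3.2.** *The $\mathbb E_2$-monoidal functors*
$$\mathrm{Rep}(\check G;\mathbb Z)\xrightarrow{\ \Psi s\ }\mathcal W(\mathbb Z)\longleftarrow\mathcal W(\mathbb S)\otimes\mathbb Z$$
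*are equivalences.*

*Proof.* By rigidity, full faithfulness of $\Psi s$ can be checked on maps from Weyl modules to the unit. For $\lambda=0$ both sides are $\mathbb Z$. For $\lambda\ne0$ the source vanishes by Kempf's theorem, and the target vanishes by Corollary 2.4 and Proposition A.1. The second functor is fully faithful by Corollary 2.4. Both are essentially surjective, because $\mathrm{Sph}(\mathbb Z)^{\mathrm{loc.c}}$ is generated by its perverse objects, and also by the objects $j_{\lambda!}\mathbb Z$. ∎

We identify these three categories. Then $\Psi$ is the geometric Satake equivalence on perverse sheaves. Passing to filtered colimits, it is t-exact on each $\mathrm{Sph}(\mathbb Z)_\Omega$, and it identifies the heart with the representations whose dominant weights lie in $\Omega$.

### 3.2. Standard and tilting objects

We use the following facts about representations over $\mathbb Z$ [Jan03, II.4, II.B, II.E]. Between Weyl modules of highest weights $\mu$ and $\lambda$, the derived Hom from the first to the second vanishes unless $\mu\le\lambda$, and it is $\mathbb Z$ if $\mu=\lambda$. Tilting modules are closed under tensor products. Higher Ext groups from a Weyl module to a tilting module vanish. Every dominant $\lambda$ is the highest weight of a tilting module, with multiplicity one.

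Write $\mathcal W=\mathcal W(\mathbb S)$. Its compact objects are dualizable, since $\Psi$ is monoidal. By Corollary 2.4, their mapping spectra are finite, and the integral homology of these spectra is computed in $\mathrm{Rep}(\check G;\mathbb Z)$.

**Proposition 3.3.**

1. *The Weyl modules lift to compact generators $\Delta_\lambda$ of $\mathcal W$. One has $\mathrm{End}(\Delta_\lambda)=\mathbb S$, and $\mathrm{Hom}(\Delta_\mu,\Delta_\lambda)=0$ unless $\mu\le\lambda$.*
2. *The localizing subcategory $\mathcal W_\Omega$ generated by the $\Delta_\lambda$, $\lambda\in\Omega$, is the right orthogonal of the $\Delta_\mu$, $\mu\notin\Omega$.*
3. *The t-structure generated by all $\Delta_\lambda$ restricts to a left and right complete t-structure on $\mathcal W_\Omega$. A compact object $M$ is connective if and only if $M\otimes\mathbb Z$ is.*
4. *Let $\mathcal T$ consist of the compact $M$ such that $M\otimes\mathbb Z$ is a tilting module. Then $\mathcal T$ generates $\mathcal W$, is closed under $\otimes$, and has connective mapping spectra. Tensoring with an object of $\mathcal T$ is right t-exact.*

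*Proof.* (1) Any lifts satisfy the assertions about mapping spectra, because a finite spectrum with zero homology is zero. Suppose that $\Delta_\mu$ has been constructed for $\mu<\lambda$. These objects form a finite exceptional collection, and mapping spectra are finite. So they generate an admissible subcategory, whose projections commute with $\otimes\,\mathbb Z$. Let $\Delta_\lambda$ be the projection of $\Psi(j_{\lambda!}\mathbb S[\dim\mathrm{Gr}^\lambda])$ to its left orthogonal. Over $\mathbb Z$ the same procedure gives the Weyl module.

For a compact $M$ and a large bound $\Omega$, the component of $M$ orthogonal to the $\Delta_\lambda$, $\lambda\in\Omega$, vanishes over $\mathbb Z$. Its endomorphism spectrum is then zero. So the $\Delta_\lambda$ generate.

(2) This follows from semiorthogonality and generation.

(3) By (2), the inclusion of $\mathcal W_\Omega$ is t-exact for the t-structure generated by its own standard objects. An object $M\in\mathcal W_\Omega$ has a functorial finite filtration with graded pieces $m_\lambda(M)\otimes\Delta_\lambda$, where $m_\lambda(M)$ is a spectrum. It is connective exactly when all $m_\lambda(M)$ are. It is coconnective exactly when all $\mathrm{Hom}(\Delta_\lambda,M)$ are. Both families of functors are jointly conservative and preserve limits and colimits, which gives completeness [HA, Proposition 1.2.1.19]. For compact $M$ the spectra $m_\lambda(M)$ are finite, and the Hurewicz theorem gives the last assertion.

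(4) Only generation needs proof; the rest can be checked over $\mathbb Z$. Filter a tilting module $V$ by sums of Weyl modules, with larger weights first. Let $V'\subset V''$ be consecutive steps, with $V''/V'$ of weight $\mu$. Higher Ext groups from $\Delta_\mu\otimes\mathbb Z$ to $V$ and to $V/V'$ vanish, so $\mathrm{Ext}^{i}(\Delta_\mu\otimes\mathbb Z,V')=0$ for $i\geq2$. If $V'$ has a compact lift $\widetilde V'$, the Hurewicz theorem gives
$$\pi_{-1}\mathrm{Hom}(\Delta_\mu,\widetilde V')\cong\mathrm{Ext}^1(\Delta_\mu\otimes\mathbb Z,V').$$
Hence $V''$ lifts too. So every tilting module lifts together with its filtration. By induction on $\lambda$, these lifts generate all $\Delta_\lambda$. ∎

Over $\mathbb Z$, the t-structure in (3) becomes the usual one.

### 3.3. The center

Write $\mathcal Z(R)$ for the $R$-linear center of $\mathcal W(R)$, and $\mathcal Z(R)_\Omega$ for its part with weights in $\Omega$. Let $\mathcal U=\int_{S^1\times\mathbb R}\mathcal W$ be the factorization homology over an annulus. By [HA, Theorem 5.3.1.30] and [Fra13, §3], the center is $\mathrm{Fun}_{\mathcal U}(\mathcal W,\mathcal W)$, and $\Phi$ is evaluation at the unit. The same holds relative to any coefficients.

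**Proposition 3.4.** *The functor $\Phi:\mathcal Z(\mathbb S)\to\mathcal W$ is monadic, and its monad preserves colimits and is right t-exact. The center of $\mathcal W\otimes\mathcal E$ is $\mathcal Z(\mathbb S)\otimes\mathcal E$, and its part with weights in $\Omega$ is $\mathcal Z(\mathbb S)_\Omega\otimes\mathcal E$.*

*Proof.* By Proposition 3.3(4), $\mathcal W$ is the category of additive presheaves of spectra on $\mathcal T$. Passing from an additive $\infty$-category to such presheaves is symmetric monoidal and preserves colimits. Hence $\mathcal U$ is the category of additive presheaves on $\mathcal U_0=\int_{S^1\times\mathbb R}\mathcal T$, formed in additive $\infty$-categories. The objects of $\mathcal U_0$ are retracts of sums of products of objects of $\mathcal T$ inserted at points of the annulus. They are dualizable, and they act on $\mathcal W$ by right t-exact functors.

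The functor $\mathcal U\to\mathcal W$, $u\mapsto u\cdot\mathbf 1$, takes compact generators to compact generators. Its right adjoint is thus conservative and colimit-preserving, and it is $\mathcal U$-linear by rigidity. Let $\mathcal A$ be its value at $\mathbf 1$. By [HA, Proposition 4.8.5.8 and Theorem 4.8.4.1],
$$\mathcal W\simeq\mathrm{RMod}_{\mathcal A}(\mathcal U),\qquad\mathcal Z(\mathbb S)\simeq\mathrm{LMod}_{\mathcal A}(\mathcal W).$$
As a presheaf on $\mathcal U_0$, the algebra $\mathcal A$ is $u\mapsto\mathrm{Hom}(u\cdot\mathbf 1,\mathbf 1)$, which is connective. So $\mathcal A$ is a colimit of objects of $\mathcal U_0$, and it acts by a right t-exact functor.

The displayed formulas commute with $\otimes\,\mathcal E$. By Proposition 3.3(2), $\mathcal Z(\mathbb S)_\Omega$ is the right orthogonal of a set of compact objects, namely the free modules on the $\Delta_\mu$ with $\mu\notin\Omega$. Such an orthogonal is also a Verdier quotient, and its formation commutes with $\otimes\,\mathcal E$. ∎

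Consequently $\mathcal Z(R)$ has a t-structure for which $\Phi$ is t-exact. It restricts to $\mathcal Z(R)_\Omega$. There it is left and right complete, because $\Phi$ is conservative and preserves limits and colimits.

Over $\mathbb Z$ we need a more explicit description. For $Z\in\mathcal Z(\mathbb Z)$ and $M\in\mathcal W(\mathbb Z)$, the $\mathcal U$-linearity of $Z$ gives isomorphisms $\Phi(Z)\otimes_pM\simeq Z(M)$. We call this the *central trivialization* of the family $\Phi(Z)\otimes_pM$ over $S^1$. The symmetric monoidal structure gives a second trivialization. Their difference is a map
$$h_Z(M):\Phi(Z)\otimes M\to\Phi(Z)\otimes M[-1].$$

**Proposition 3.5** (compare [BZFN10])**.** *One has $\mathcal Z(\mathbb Z)=\mathrm{Mod}_\Lambda(\mathcal W(\mathbb Z))$, where*
$$\Lambda=\mathbf 1\otimes_{\mathbb Z[\check G]}\mathbf 1,\qquad H^{-i}(\Lambda)=\textstyle\bigwedge^i\check{\mathfrak g}^* .$$
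*Here $\mathbb Z[\check G]$ is the coordinate ring with the conjugation action. If $M$ is a lattice, then $h_Z(M)$ acts on cohomology by $\sum_j\xi_j\otimes e_j$, where $(e_j)$ and $(\xi_j)$ are dual bases of $\check{\mathfrak g}$ and $H^{-1}(\Lambda)$. If $Z$ lies in the heart, then $h_Z=0$.*

*Proof.* Since $\mathcal W(\mathbb Z)$ is symmetric monoidal, its factorization homology over the annulus is its tensor with $S^1$. By rigidity this is the category of modules over the coend $\mathbb Z[\check G]$. The sign in the symmetry does not change the multiplication of the coend, since $V^\vee\otimes V$ is even for homogeneous $V$. The algebra $\mathcal A$ becomes the augmentation module $\mathbf 1$. This gives the formula for the center, and smoothness of $\check G$ gives the cohomology of $\Lambda$.

Inserting $M$ along the circle gives the free module $\mathbb Z[\check G]\otimes M$, with monodromy the universal element $g\in\check G$. Over $\Lambda$ this automorphism has two trivializations. Their difference, tensored over $\Lambda$ with $\Phi(Z)$, is $h_Z(M)$. For a lattice, the difference is the class of $g-1$ in $(I/I^2)\otimes\mathrm{End}(M)$, where $I$ is the augmentation ideal. This class is $\sum\xi_j\otimes e_j$. The two trivializations agree after base change along $\Lambda\to H^0(\Lambda)=\mathbf 1$, which gives the last assertion. ∎

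We do not need $\Lambda$ itself to be bounded. Its bounded truncation is compact, and the fibre of the truncation map is infinitely connective. Hence, for $M$ bounded in the t-structure,
$$\mathcal Hom(\Lambda,M)\simeq B'\otimes M,\qquad\text{where } B'=\mathcal Hom(\Lambda,\mathbf 1),\quad H^i(B')=\textstyle\bigwedge^i\check{\mathfrak g}.\tag{3.1}$$

## 4. The Satake functor is an equivalence

In §§4.1–4.3 the coefficients are $\mathbb Z$. Let $\Psi^R$ and $\Phi^R$ be the right adjoints of $\Psi$ and $\Phi$, and put
$$A=\Psi^R(\mathbf 1),\qquad B=\Psi(A).$$
Since $\Psi$ preserves compact objects, $\Psi^R$ preserves colimits. By rigidity, $\Psi^R\Psi F\simeq A\otimes F$.

### 4.1. An upper bound from Artin vanishing

Let $I^+\subset G_{\mathcal O}$ be the preimage of $N$. Put $I_1=\mathrm{Ad}(z^{-\rho^\vee})I^+$ and $N_1=I_1\cap N_{\mathcal K}$. The character $\chi|_{N_1}$ extends to $I_1$, trivially on the opposite Borel part. The orbit $Y_1=I_1e=N_1e$ is an affine space of dimension $D=\sum_{\alpha>0}\mathrm{ht}(\alpha)$, closed in $Y$.

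The stabilizer $K=I_1\cap G_{\mathcal O}$ is contained in $I^+$. For $\alpha>0$, its $(-\alpha)$-root part is $z^{1+\mathrm{ht}(\alpha)}\mathcal O$, whereas that of $I^+$ is $z\mathcal O$. The other parts agree. So $I^+/K$ is an affine space of the same dimension $D$.

The next lemma is a form of the comparison between the Whittaker and Iwahori–Whittaker models [Ras21].

**Lemma 4.1.** *Restriction gives $\varphi(F)\simeq C_c(\{y\in Y_1:\operatorname{Re}\chi(y)\le0\},F)$.*

*Proof.* Define $\mathrm{Vac}_1$ like $\mathrm{Vac}$, with $Y_1$ in place of $Y$. The sheaf $F\star\mathrm{Vac}_1$ is $I_1$-equivariant, and $\mathrm{Gr}$ is the union of the orbits $I_1z^\nu e$. As in Lemma 2.3, the sheaf vanishes over those with $\nu$ not dominant. For dominant $\nu$ one has $I_1z^\nu e=N_1z^\nu e\subset Y^\nu$. So the sheaf vanishes over $Y\setminus Y_1$.

Now integrate along the fibres $nY_1$ of $Y\to N_{\mathcal K}/N_1$. The contribution of $nY_1$ to $\varphi(F)$ is the stalk of $F\star\mathrm{Vac}_1$ at $(n^{-1}e,-\operatorname{Re}\chi(n))$. It vanishes unless $n\in N_1$. ∎

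**Proposition 4.2.** *The object $A$ belongs to $\mathrm{Sph}(\mathbb Z)^{\mathrm{loc.c}}$ and is supported on the neutral component. For every field $k$, the complex $B\otimes k$ lies in degrees $[0,d]$, and $H^0(B\otimes k)=k$.*

*Proof.* Suppose first that $G$ is not a torus, so that $\chi:Y_1\to\mathbb C$ is smooth. Let $j:\mathbb C\setminus\{1\}\to\mathbb C$ be the inclusion. The sheaf $j_*\mathbb Z$ is constant on $\{\operatorname{Re}\le0\}$. It has no compactly supported cohomology on $\{\operatorname{Re}>0\}$, where $\chi_!(F|_{Y_1})$ is constant. Lemma 4.1 therefore gives $\varphi(F)\simeq C_c(Y_1,F\otimes\chi^*j_*\mathbb Z)$. By Verdier duality,
$$\varphi(F)^\vee\simeq\mathrm{Hom}_{\mathrm{Gr}}(F,\mathcal L),\qquad\mathcal L=i_*u_!\mathbb Z[2D],$$
where $u:Y_1\setminus\chi^{-1}(1)\to Y_1$ and $i:Y_1\to\mathrm{Gr}$ are the inclusions. For a torus the same formula holds with $\mathcal L$ the skyscraper at $e$ and $D=0$.

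The complex $\mathcal L$ is equivariant for the pro-unipotent group $K$. By Corollary 2.4, $A$ is its $*$-averaging from $K$ to $G_{\mathcal O}$. This proves the first assertion.

Artin's theorem says that $*$-pushforward along an affine morphism is right t-exact [BBD82, §4.1]. As $i$ is affine, $\mathcal L$ lies in perverse degrees $\le-D$. Averaging over a smooth affine variety of dimension $n$ raises such a bound by at most $n$. Averaging over a smooth projective one raises it by at most $2n$. Average successively over $I^+/K$, over $T$, and over the flag variety. We find that $A$ lies in degrees at most
$$-D+D+\dim T+2\dim N=d.$$
Hence so does $B\otimes k$.

Finally, $\mathrm{Hom}(F,A\otimes k)=\mathrm{Hom}(\Psi F,\mathbf 1\otimes k)$. Since $\Psi$ is t-exact and an equivalence on hearts, $A\otimes k$ is coconnective and its $H^0$ is $\mathbf 1\otimes k$. ∎

### 4.2. A lower bound from linking

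The zero weight space of $H^{-1}(\Lambda)=\check{\mathfrak g}^*$ is $X_*(T)$. Through $\mathrm{Sat}$, it acts on $H^*(\Psi F)$ with degree $-1$. On highest weight spaces we identify this action with that of $\pi_1(T)=X_*(T)$.

**Proposition 4.3.** *Let $C$ be $\mathbb Z$ or $\mathbb F_2$, and let $\gamma\in H^2(BT;C)=\mathrm{Hom}(X_*(T),C)$. Let $F\in\mathrm{Sph}(\mathbb Z)^{\mathrm{loc.c}}$ be supported on the closure of $\mathrm{Gr}^\mu$. Suppose that its $T$-equivariant stalk at $z^\mu$ is $\mathrm{fib}(\gamma:\mathbb Z\to C[2])[\dim\mathrm{Gr}^\mu]$. Then each dominant $\lambda\in X_*(T)$ acts from*
$$H^0(\Psi F)_\mu\cong\mathbb Z\quad\text{to}\quad H^{-1}(\Psi F)_\mu\cong C$$
*by $\pm\gamma(\lambda)$.*

*Proof.* Put $F'=J_!(\lambda)$. Fusion is monoidal for convolution, so for $p\in S^1$ there are two isomorphisms
$$F\otimes_pF'\simeq(F\otimes_p\mathbf 1)\star(\mathbf 1\otimes_pF')\simeq F\star F',$$
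$$F\otimes_pF'\simeq(\mathbf 1\otimes_pF')\star(F\otimes_p\mathbf 1)\simeq F'\star F.$$
Comparing them gives a loop of isomorphisms $F\star F'\simeq F'\star F$, hence a map $\beta:F\star F'\to F\star F'[-1]$. The same unit constraints occur in both lines. By naturality, $\beta$ is unchanged if we replace them by any other trivializations of the families $F\otimes_p\mathbf 1$ and $\mathbf 1\otimes_pF'$.

On the weight space $\mu+\lambda$, the map $\beta$ induces a homomorphism $\mathbb Z\to C$ from $H^0$ to $H^{-1}$. We compute it in two ways.

*On the dual side.* After applying $\Psi$, the two isomorphisms become the central trivializations of $\mathrm{Sat}F$ and $\mathrm{Sat}F'$. Up to sign, $\Psi\beta$ is therefore the difference of $h_{\mathrm{Sat}F}(\Psi F')$ and $h_{\mathrm{Sat}F'}(\Psi F)$. By Proposition 3.5, the second vanishes and the first is $\sum\xi_j\otimes e_j$. Apply this to a product $v_\mu\otimes v_\lambda$ of highest weight vectors. Each root term raises one of the two weights, and so vanishes. The Cartan terms give $(\lambda\cdot v_\mu)\otimes v_\lambda$.

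*On the Grassmannian.* The highest weight space is the stalk on the open orbit. Consider the family with two points $a,b$ over $\mathbb C^2$. The circle $\mathbb E_2(2)$ is traced by a closed zigzag of pairs of discs whose centres wind once around each other. All the simplices attached to this zigzag in Construction 2.6 map to $\mathbb C^2$. Hence the loop defining $\beta$ is obtained by specializing the factorization isomorphism
$$F_a\star F'_b\simeq F'_b\star F_a\qquad(a\ne b)$$
to the diagonal, along each direction of $a-b$.

Restrict both sheaves to the section $(z-a)^\mu(z-b)^\lambda$. Along it, each convolution fibre meets the support in one point, given by the corresponding order of the two factors. So both restrictions are constant on $\mathbb C^2$, with value $F_{z^\mu}\otimes F'_{z^\lambda}$.

For $a\neq b$, the factor $(z-b)^\lambda$ belongs to $T_{\mathcal O}$ at $a$. To identify the first sheaf with the external product, one removes this factor by the right equivariance of $F$. For the second sheaf one uses left equivariance. The two identifications differ by the action of $(a-b)^{\pm\lambda}\in T$ on $F_{z^\mu}$. Similarly, at $b$ they differ by the action of $(b-a)^{\pm\mu}$ on $F'_{z^\lambda}$.

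As $a-b$ goes around the circle, these elements trace the loops $\pm\lambda$ and $\pm\mu$ in $T$. The second acts trivially, since $F'_{z^\lambda}$ lies in a single degree. The first acts by $\pm\gamma(\lambda)$. ∎

**Lemma 4.4.** *For $\mu$ regular dominant and $C=\mathbb Z$, every $\gamma\in X^*(T)$ occurs in Proposition 4.3.*

*Proof.* Write $j_!$ and $j_*$ for the two extensions of $\mathbb Z[\dim\mathrm{Gr}^\mu]$. The stabilizer of $z^\mu e$ is homotopy equivalent to $T$, so $\mathrm{Ext}^2(j_!,J_*(\mu))=H^2(BT;\mathbb Z)$.

The fibre $E$ of $j_!\to J_!(\mu)$ is supported on the boundary, in perverse degrees $\le-1$. The $!$-restriction of $J_*(\mu)$ to the boundary is $(\tau^{\ge1}j_*)[-1]$, which lies in degrees $\ge2$. Thus $\mathrm{Ext}^2(E,J_*(\mu))=0$. So $\gamma$ extends to a map $J_!(\mu)\to J_*(\mu)[2]$, and we take its fibre. ∎

### 4.3. Comparison of comonads

The functor $\mathrm{Sat}$ induces a morphism of comonads $\Psi\Psi^R\to\Phi\Phi^R$. The monoidal sections $s$ and $\mathrm{Sat}\circ s$ make it linear over the compact objects of $\mathcal W(\mathbb Z)$. The second section is the standard one coming from the symmetry. Indeed, both send lattices to the heart, on which $\Phi$ is an equivalence.

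By the projection formula and (3.1), the two comonads are $B\otimes-$ and $B'\otimes-$ on bounded objects. The morphism between them is given by a map of coalgebras
$$f:B\to B'.$$

The coalgebra $B$ is a bialgebra in the homotopy category. To see this, note that $\Psi\Psi^R$ is a braided lax monoidal comonad, because $\Psi$ is $\mathbb E_2$-monoidal. The section $s$ gives a monoidal transformation $M\to\Psi\Psi^RM$. The projection isomorphism
$$B\otimes M\to\Psi\Psi^R\mathbf 1\otimes\Psi\Psi^RM\to\Psi\Psi^RM$$
is therefore monoidal in $M$. Hence the comultiplication $B\to\Psi\Psi^RB\simeq B\otimes B$ is multiplicative. By Proposition 4.2 all weights of $B$ are even. So $H^*(B\otimes k)$ is a connected graded bialgebra with the usual sign rule, for every field $k$.

**Theorem 4.5.** *The map $f$ is an isomorphism.*

*Proof.* Put $Q=H^{-1}(B^\vee)$. The unit splits off $B$, so Proposition 4.2 gives $Q\otimes k=H^1(B\otimes k)^*$ for every field $k$. The dual of $f$ induces a map of representations
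$$g:\check{\mathfrak g}^*\to Q.$$
For $F\in\mathrm{Sph}(\mathbb Z)^{\mathrm{loc.c}}$, the action of $\Lambda$ on $\Psi F$ is adjoint to $\Psi F\to B\otimes\Psi F\to B'\otimes\Psi F$. Hence the action of $\check{\mathfrak g}^*$ on $H^*(\Psi F)$ factors through $g$. We first prove that $g$ is an isomorphism.

*Weight zero.* Let $g_0:X_*(T)\to Q_0$ be the weight zero part. By Proposition 4.3 and Lemma 4.4, for each $\gamma\in X^*(T)$ there is a functional $q:Q_0\to\mathbb Z$ with $q(g_0\lambda)=\pm\gamma(\lambda)$ for all dominant $\lambda$. These $\lambda$ are Zariski dense, so $q\circ g_0=\pm\gamma$. Thus $g_0$ is split injective.

*The rank.* Let $\alpha^\vee$ be a root of $\check G$, with root vector $e_\alpha$ and dual vector $\xi_\alpha\in\check{\mathfrak g}^*$. In the coadjoint representation,
$$e_\alpha\cdot\xi_\alpha=\pm\alpha^\vee\in X_*(T).\tag{4.1}$$
So $g$ is injective on every weight space, and $Q$ has rank at least $d$. By Proposition 4.2 and Lemma A.2, $\dim Q\otimes k=d$ for every $k$. Hence $Q$ is free of rank $d$, and $g_0$ is an isomorphism.

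*Root spaces.* Write $g(\xi_\alpha)=m\eta$, where $m>0$ and $\eta$ generates its weight space. By (4.1),
$$g_0(\alpha^\vee)=\pm m\,e_\alpha\eta ,$$
so $m$ divides $\alpha^\vee$ in $X_*(T)$. As $\langle\alpha,\alpha^\vee\rangle=2$, we have $m\le2$.

Suppose that $m=2$. Then $\alpha^\vee$ pairs evenly with every root of $G$. So $\alpha$ is a short root in a component of type $B_n$, with $n\ge1$. Let $\gamma=\varepsilon_1+\dots+\varepsilon_n$ be the sum of the positive short roots of that component. It pairs evenly with all coroots, and $\gamma(\alpha^\vee/2)=\pm1$. Its reduction defines a class in $\mathrm{Hom}(\pi_1G,\mathbb F_2)=H^2(BG;\mathbb F_2)$.

Let $F$ be the fibre of the corresponding map $\mathbb Z\to\mathbb F_2[2]$, placed at $e$. The action on $H^*(\Psi F)$ is a $\check G$-invariant functional $w:Q\to\mathbb F_2$. By Proposition 4.3 with $\mu=0$, the composite $w\circ g_0$ is $\gamma$ modulo $2$. Invariance gives
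$$0=w(e_\alpha\eta)=w\big(g_0(\alpha^\vee/2)\big)=1,$$
a contradiction. So $g$ is an isomorphism.

*Conclusion.* For every field $k$, the map $H^*(B\otimes k)\to H^*(B'\otimes k)$ of connected coalgebras is injective in degree one. A nonzero element of least degree in its kernel would be primitive, and by Lemma A.2 all primitives have degree one. So the map is injective. Its source has dimension at least $2^d$ by Lemma A.2, and its target has dimension $2^d$ by (3.1). Thus $f\otimes k$ is an isomorphism for every $k$. Since $B$ and $B'$ are perfect over $\mathbb Z$, so is $f$. ∎

### 4.4. Proof of the main result

A t-exact functor between left and right complete categories is an equivalence as soon as it is one on bounded objects. By Recall 2.1 and §3.3, we may use this for $\mathrm{Sat}:\mathrm{Sph}(R)_\Omega\to\mathcal Z(R)_\Omega$.

*Step 1: integral coefficients.* The functor is t-exact. It is an equivalence on hearts, because both hearts are identified with that of $\mathcal W(\mathbb Z)_\Omega$.

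Let $F,F'$ have bounded support and be bounded in the t-structure. Let $c(F')$ be the fibre of
$$\mathrm{Hom}(F,F')\to\mathrm{Hom}(\mathrm{Sat}F,\mathrm{Sat}F').$$
By Theorem 4.5, $\mathrm{Sat}(A\otimes F')\simeq\Phi^R\Psi F'$. Adjunction then gives $c(A\otimes F')=0$. If $\bar A$ is the cofibre of $\mathbf 1\to A$, it follows that $c(F')\simeq c(\bar A^{\otimes n}\otimes F')[-n]$ for all $n$. The cohomology objects of $\bar A$ are lattices in positive degrees. So these spectra become arbitrarily coconnective, and $c(F')=0$.

Thus $\mathrm{Sat}$ is fully faithful on bounded objects and an equivalence on hearts. It is therefore an equivalence on bounded objects, and hence on $\mathrm{Sph}(\mathbb Z)_\Omega$.

*Step 2: the sphere.* For compact $F\in\mathrm{Sph}(\mathbb S)_\Omega$, membership of $\Psi F$ in $\mathcal W_\Omega$ and its connectivity can both be checked over $\mathbb Z$, by Proposition 3.3. So $\mathrm{Sat}$ maps $\mathrm{Sph}(\mathbb S)_\Omega$ to $\mathcal Z(\mathbb S)_\Omega$ and is right t-exact.

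By Propositions 3.2 and 3.4, on $\mathbb Z$-module objects it induces the equivalence of Step 1. Every object in the heart of either category is canonically a $\mathbb Z$-module. Hence $\mathrm{Sat}$ induces an equivalence of hearts, and by right completeness it is t-exact. For $F,F'$ in the heart,
$$\mathrm{Hom}(F,F')=\mathrm{Hom}_{\mathbb Z}(F\otimes\mathbb Z,F')\simeq\mathrm{Hom}_{\mathbb Z}(\mathrm{Sat}F\otimes\mathbb Z,\mathrm{Sat}F')=\mathrm{Hom}(\mathrm{Sat}F,\mathrm{Sat}F').$$
So $\mathrm{Sat}$ is an equivalence on bounded objects, and hence an equivalence $\mathrm{Sph}(\mathbb S)_\Omega\simeq\mathcal Z(\mathbb S)_\Omega$.

*Step 3: general coefficients.* Tensor this equivalence with $\mathcal E$. Recall 2.1(a) and Proposition 3.4 give assertion (1) of Theorem 1.2.

*Step 4: compactness.* On compact objects of $\mathcal W_\Omega$, the multiplicity functor $m_\lambda$ is $\mathrm{Hom}(-,\nabla_\lambda)^\vee$, where $(\nabla_\lambda)$ is the dual exceptional collection. By Corollary 2.4, $m_\lambda\Psi$ lies in the thick subcategory of functors generated by those of the form $F\mapsto\varphi(F'^\vee\star F)$. Each of these is a finite extension of shifted stalk functors. These relations extend by colimits to $\mathrm{Sph}(\mathbb S)_\Omega$ and survive tensoring with $\mathcal E$. So if $F$ has compact stalks, all $m_\lambda(\Psi F)$ are compact, and so is $\Psi F$.

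Conversely, suppose that $\Psi F$ is compact, and let $\lambda$ be maximal in $\Omega$. The orbit $Y^{w_0\lambda}$ meets $\bigcup_{\nu\in\Omega}\mathrm{Gr}^\nu$ only in the point $z^{w_0\lambda}e$ [MV07, §3]. Hence the stalk of $\Psi F$ at $(z^{-w_0\lambda}e,0)$ is naturally the stalk of $F$ on $\mathrm{Gr}^\lambda$. The stalk functor on $\mathcal W$ preserves compact objects, so it has a colimit-preserving right adjoint, and the same holds after tensoring with $\mathcal E$. Thus $j_{\lambda!}j_\lambda^*F$ has compact stalks, and its image under $\Psi$ is compact. Apply induction to the cofibre of $j_{\lambda!}j_\lambda^*F\to F$, which has the bound $\Omega\setminus\{\lambda\}$. This proves assertion (2). ∎

## Appendix A. Recollections and complements

### A.1. The Casselman–Shalika formula

The geometric Casselman–Shalika formula is proved in [FGV01] for coefficients of characteristic zero. Betti and motivic versions with general ring coefficients appear in [San26] and [CvdHS26]. We deduce the form we need from the following modular statement [BGMRR19, Theorem 3.9 and its proof].

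Let $G$ be adjoint over $\overline{\mathbb F}_p$. Let $k$ be a finite field of characteristic $\ell\neq p$ containing the $p$-th roots of unity. Then the standard Iwahori–Whittaker sheaves satisfy
$$\Delta^{\mathrm{IW}}_{\rho^\vee}\star J_!(\lambda;k)\simeq\Delta^{\mathrm{IW}}_{\lambda+\rho^\vee}.$$
Here $\Delta^{\mathrm{IW}}_\nu$ is the extension by zero of a shifted Artin–Schreier local system on the $I^+$-orbit of $z^\nu e$.

**Proposition A.1.** *For every dominant $\lambda\ne0$, one has $\varphi(J_!(\lambda))=0$.*

*Proof.* If $\lambda$ is not in the coroot lattice, the support misses $Y$. Otherwise we may replace $G$ by its adjoint group. Since $\varphi(J_!(\lambda))$ is perfect and $J_!(\lambda)\otimes\mathbb F_\ell=J_!(\lambda;\mathbb F_\ell)$ [MV07, Proposition 8.1], we may work modulo a prime $\ell$.

By Lemma 4.1, it suffices to show that $M=\chi_!(J_!(\lambda;\mathbb F_\ell)|_{Y_1})$ has constant cohomology sheaves on the affine line. This can be checked in the étale topology over $\overline{\mathbb F}_p$ for large $p$ [BBD82, §6.1], and after extending the coefficients.

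The complex $M$ is equivariant for dilations, through $\rho^\vee$. So its global sections equal its stalk $M_0$. The cone of the map from the constant complex $M_0$ to $M$ is extended by zero from a constant complex on $\mathbb G_m$, with some value $E$. If $\mathcal L_\psi$ is an Artin–Schreier sheaf, then $R\Gamma_c(\mathbb A^1,M\otimes\mathcal L_\psi)\simeq E[-1]$.

After translation by $z^{\rho^\vee}$, this complex is a shift of the stalk of $\Delta^{\mathrm{IW}}_{\rho^\vee}\star J_!(-w_0\lambda;k)$ at $z^{\rho^\vee}e$. That stalk vanishes, because the convolution is extended by zero from a different orbit. Hence $E=0$. ∎

### A.2. Connected bialgebras

The following is Hopf's classical argument.

**Lemma A.2.** *Let $H$ be a nonnegatively graded bialgebra over a field $k$. Suppose that $H^0=k$, that $H^i=0$ for $i>d$, and that $\dim H^1\ge d$. Then $\dim H^1=d$, every primitive element lies in $H^1$, and $\dim H\ge2^d$.*

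*Proof.* Let $x_1,\dots,x_m$ be linearly independent homogeneous primitive elements. Consider the reduced iterated coproduct with values in $(H^{>0})^{\otimes r}$. It kills products of fewer than $r$ of the $x_i$. For $i_1<\dots<i_r$, it sends $x_{i_1}\cdots x_{i_r}$ to the signed sum of the permutations of $x_{i_1}\otimes\dots\otimes x_{i_r}$. These sums are linearly independent in every characteristic. So the $2^m$ ordered squarefree monomials are linearly independent. In particular $x_1\cdots x_m\neq0$, and therefore $\sum\deg x_i\le d$. All elements of $H^1$ are primitive, and the three assertions follow. ∎
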